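\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\HH{\mathbb H}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cJ{\mathcal J}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\sD{\mathsf D}
\newcommand\sG{\mathsf G}
\newcommand\se{\mathsf e}
\newcommand\sn{\mathsf n}
\newcommand\nF{n_{\rm F}}
\newcommand\tr{\operatorname{Tr}}
\newcommand\supp{\operatorname{supp}}
\newcommand\ps[1]{\langle #1\rangle}
\newcommand\proj[1]{|#1\rangle\langle #1|}
\renewcommand\epsilon{\varepsilon}

\title[Screening in Anderson insulators]{Screening in Anderson Insulators: the
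Macroscopic Law of the reduced Hartree-Fock Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fermi level of an Anderson insulator lies among localized states of
positive density. Linear response theory treats such a material as a
dielectric, and Thomas-Fermi theory treats it as a metal. We determine how it
screens external charges in the zero temperature reduced Hartree-Fock model with
Coulomb interaction. The host is the Anderson model on $\Z^3$, anywhere in the
fractional moment regime, and the coupling is arbitrary. We first prove that the
linearized equation homogenizes to a Poisson equation with a finite dielectric
constant $\epsilon$, although there is no spectral gap. We next show that in the
nonlinear model every local defect, however small, is totally screened. Finally
we derive the macroscopic law which connects these two behaviours. It is the
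semilinear equation $-\epsilon\Delta W+\kappa_+W_+^2-\kappa_-W_-^2=\nu$, where
$\kappa_\pm$ is a mean electrostatic capacity of the eigenfunctions at the Fermi
level.
\end{abstract}

\maketitle

\section{Introduction}

Screening is one of the usual criteria for telling insulators from conductors.
It has been studied mathematically for ordered materials, mostly in the reduced
Hartree-Fock (rHF) model, which is Hartree-Fock theory without exchange. For
crystals with a spectral gap, Canc\`es, Deleurence and Lewin \cite{CDL}
constructed the ground state in the presence of a local defect. Canc\`es and
Lewin \cite{CL} then showed that such a crystal is a dielectric: on large scales
the potential of an external charge solves a Poisson equation with the
Adler-Wiser permittivity. At positive temperature, on the contrary, Levitt
\cite{Lev} proved that small defects are totally screened.

Much less is known in the presence of disorder. Ground states of random rHF
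crystals were constructed in \cite{CLL}, where the lack of screening estimates
is pointed out as an obstacle in the Coulomb case. The response to defects was
analyzed in \cite{Lah}, for short range interactions and small perturbations of
a gapped crystal. To our knowledge, no result on Coulomb screening covers
\emph{Anderson insulators}, which have only a mobility gap.

For these materials there are two natural predictions. As the states at the
Fermi level are localized, the Kubo polarizability should be finite, which
suggests a dielectric. As their density $\nF$ is positive, the material is
compressible, which suggests the Thomas-Fermi law $-\Delta V+\nF V=\nu$ of a
metal. The two correspond to different orders of limits, see
\cite[Appendix A]{BGM}. Even within linear response the situation is not
settled. Feigel'man, Ivanov and Cuevas \cite[Section III.A]{FIC} stress that the
dielectric constant is not given by the averaged polarizability, because the
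microscopic field is inhomogeneous. It has to be extracted from the random
equation of the random phase approximation (RPA), a problem which they leave
open. One is thus led to two questions:
\begin{enumerate}
\item does the random RPA equation have a finite macroscopic dielectric constant?
\item which macroscopic law does the self-consistent ground state obey?
\end{enumerate}

We answer both for the Anderson model on $\Z^3$. The answer to the first one is
yes, and the constant $\epsilon$ is given by a cell formula. The answer to the
second one is neither of the two predictions. We prove that every local defect
is totally screened, and that the macroscopic potential solves
\begin{equation}\label{eq:law}
\boxed{-\epsilon\Delta W+\kappa_+W_+^2-\kappa_-W_-^2=\nu}
\end{equation}
where $W_\pm=\max(\pm W,0)$ and $0<\kappa_\pm<\infty$. More precisely, a charge
spread over a length $\eta^{-1}\gg1$ obeys \eqref{eq:law} when its total amount
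is of order $\eta$. Smaller charges see a dielectric and larger ones are
perfectly screened.

The mechanism is the following. An empty localized state of small energy $E>0$
starts to fill when the potential $W$ around it exceeds $E$. The charge that it
receives lowers the potential locally, and the level stays pinned at the Fermi
energy. The state therefore behaves as a small conductor, of some capacity $c$,
and it carries the charge $c\,(W-E)$. Summing over $0<E<W$ gives a density
proportional to $W^2$. This is an instance of the ``strange term'' of Cioranescu
and Murat \cite{CM}, known for prescribed random obstacles from \cite{CaM,GHV}.
Here the obstacles are created by the eigenfunctions of a random operator, and
they sit in a nonlocal medium whose coefficients are unbounded and correlated
with them.

As in \cite{CDL,CL}, the response of the Fermi sea only involves the gradient of
the potential. In the absence of a gap, we control the small denominators by
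Minami's estimate, as Klein, Lenoble and M\"uller \cite{KLM} did for the
conductivity. We also use classical tools of stochastic homogenization
\cite{JKO} and of rank one perturbation theory \cite{SW}.

Section~\ref{sec:model} presents the model. Section~\ref{sec:linear} deals with
the linear response and defines $\epsilon$, and Section~\ref{sec:capacity}
defines $\kappa_\pm$. The two main theorems are stated in
Sections~\ref{sec:defect} and~\ref{sec:macro}. Section~\ref{sec:proofs} contains
the proofs.

\section{The reduced Hartree-Fock model for Anderson insulators}\label{sec:model}

\subsection{Notation}
Functions and operators are real, except for resolvents at complex energies. We
write $\|\cdot\|$ for the $\ell^2$ norm of a function or of a kernel,
$\ps x=1+|x|$, and $B_r(x)$ for the ball of radius $r$ in $\Z^3$, with
$B_r=B_r(0)$. The lattice gradient is $\nabla$, and $\sG$ is the Green function
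of $-\Delta=\nabla^*\nabla$. The dual of
$\dot H^1=\{U\in\ell^6\,|\,\nabla U\in\ell^2\}$ is the Coulomb space $\cC$, with
$\|f\|_\cC^2=\ps{f,\sG\star f}$. One has
\[
c\|f\|\le\|f\|_\cC\le C\|f\|_{\ell^{6/5}}\le C\|f\|_{\ell^1},\qquad
\|\nabla^*F\|_\cC\le\|F\|.
\]

\subsection{The host material}
The mean-field Hamiltonian of the host is
\[
\boxed{H=-\lambda\Delta+\omega}\qquad\text{on }\ell^2(\Z^3),
\]
where $\lambda>0$ and the $\omega_x$ are independent, with a common continuous
and compactly supported density $p$. Translating $p$, we put the Fermi level at
$0$. We denote by $H_\Lambda$ the restriction of $H$ to $\ell^2(\Lambda)$, and
assume that there is a mobility gap: for some open interval $I\ni0$, some
$0<\alpha<1$ and some $C,c>0$,
\begin{equation}\label{eq:loc}
\E\,|(H_\Lambda-z)^{-1}(x,y)|^\alpha\le Ce^{-c|x-y|}
\quad\text{for all }\Lambda\subset\Z^3,\ \operatorname{Re}z\in I,\ z\notin\R.
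\end{equation}
This is the usual fractional moment condition \cite{AM,ASFH}. It holds in
particular for $\lambda$ small.

Let $\hat\omega=(\omega_x)_{x\ne0}$ and let
$R(z)=(H_{\Z^3\setminus\{0\}}-z)^{-1}$, extended by $0$ at the origin. The vector
\[
g_z=\delta_0-R(z)H\delta_0
\]
depends only on $\hat\omega$. By \eqref{eq:loc} it is also defined, almost
surely, at any fixed $E\in I$. It then satisfies
\[
(H-E)g_E=(\omega_0-v_E)\,\delta_0
\]
for a number $v_E$ depending only on $\hat\omega$. Thus $v_E$ is the value of
$\omega_0$ which makes $E$ an eigenvalue. We abbreviate $R=R(0)$, $g=g_0$ and
$v=v_0$. The density of states at the Fermi level is $\nF=\E\,p(v)$ (see
\eqref{eq:palm} below), and our second assumption is
\begin{equation}\label{eq:dos}
\nF>0.
\end{equation}
When $\lambda\to0$ we have $v\to0$ in probability. Hence \eqref{eq:loc} and
\eqref{eq:dos} both hold if $p(0)>0$ and $\lambda$ is small. They are in force
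throughout the article.

\subsection{The perturbed material}
Let $P^\pm=1(\pm H>0)$, so that $P^-$ is the Fermi sea and $P^++P^-=1$ almost
surely. We write $Q^{+-}=P^+QP^-$, and so on. Following \cite{CDL}, we describe a
state by $P^-+Q$ with $Q$ in
\[
\cK=\{Q=Q^*\ |\ -P^-\le Q\le P^+\},
\]
and we set $\rho_Q(x)=Q(x,x)$. In the presence of an external charge
$\nu\in\cC$, the energy relative to the host is
\begin{equation}\label{eq:energy}
\cE_\nu(Q)=\cT(Q)+\frac12\|\nu-\rho_Q\|_\cC^2,\qquad
\cT(Q)=\tr|H|^{\frac12}(Q^{++}-Q^{--})|H|^{\frac12}.
\end{equation}
This is the rHF model for electrons in the potential $\omega$ and in a background
charge which neutralizes $P^-$. A coupling constant in front of the Coulomb term
can be absorbed by rescaling $H$, so that no smallness of the interaction is
assumed.

\begin{proposition}[Existence of a ground state]\label{prop:exist}
For every $\nu\in\cC$, the energy $\cE_\nu$ has a minimizer on $\cK$. The
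density $\rho_\nu$ of a minimizer is unique.
\end{proposition}

Our object of study is the total potential
$V_\nu=\sG\star(\nu-\rho_\nu)\in\dot H^1$.

\section{Linear response and the dielectric constant}\label{sec:linear}

Let $\cL A=|H|A+A|H|$ act on Hilbert-Schmidt operators. In second order
perturbation theory, adding a potential $-U$ to $H$ lowers the energy of the Fermi
sea by $\|YU\|^2/2$, where
\[
YU=\sqrt2\,\cL^{-\frac12}(P^+UP^-).
\]
The independent particle polarizability is $-Y^*Y$. With
$P_t^\pm=e^{-t|H|}P^\pm$, we have $(YU)(x,y)=\sum_zY(x,y;z)U(z)$, where
\begin{equation}\label{eq:Y}
Y(x,y;z)=\sqrt{\frac2\pi}\int_0^\infty P_t^+(x,z)P_t^-(z,y)\,\frac{dt}{\sqrt t}.
\end{equation}
We take \eqref{eq:Y} as the definition of $Y$.

\begin{proposition}[Integrability of the response]\label{prop:Y}
For every $N$,
\[
\|Y(x,y;z)\|_{L^{7/2}(\PP)}\le C_N\ps{|x-z|+|y-z|}^{-N}.
\]
Moreover $\sum_zY(x,y;z)=0$ almost surely.
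\end{proposition}

So $YU$ is defined for polynomially bounded $U$, and it depends only on
$\nabla U$. We consider pairs $S=(F,\Psi)$ made of a vector field and a kernel,
and we put
\[
|S(x)|^2=|F(x)|^2+\sum_y\Psi(x,y)^2,\qquad
\sD U=(\nabla U,YU),\qquad \sD^*S=\nabla^*F+Y^*\Psi.
\]
The RPA equation is $\sD^*\sD V=\nu$. By its solution we mean the minimizer of
$\frac12\|\sD V\|^2-\ps{\nu,V}$ on $\{V\in\dot H^1\,|\,YV\in\ell^2\}$. The
dielectric constant is
\begin{equation}\label{eq:eps}
\boxed{\epsilon=\inf_\phi\ \E\,|\sD(x_1+\phi)(0)|^2}
\end{equation}
where $\phi$ runs over the bounded stationary random functions on $\Z^3$. We have
$1\le\epsilon\le1+\chi<\infty$, where $\chi=\E\sum_y(Yx_1)(0,y)^2$ is the Kubo
polarizability. The infimum over $\phi$ accounts for the local fields.

\begin{proposition}[Homogenization of the RPA equation]\label{prop:rpa}
Let $\nu\in C_c^\infty(\R^3)$ and let $V_\eta$ solve
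$\sD^*\sD V_\eta=\eta^2\nu(\eta\,\cdot)$. When $\eta\to0$, the function
$V_\eta(\lfloor\cdot/\eta\rfloor)$ converges in $L^6(\R^3)$, in probability, to
the solution $W\in\dot H^1(\R^3)$ of $-\epsilon\Delta W=\nu$.
\end{proposition}

\section{The capacity of a state at the Fermi level}\label{sec:capacity}

When $\omega_0=v$, the operator $H$ has the zero mode $g$, of density
$\rho=g^2/\|g\|^2$. Approaching this value from above or from below amounts to
regarding the mode as empty or as occupied. We shall see that $Y$ has
corresponding limits $Y^\pm$ as $\omega_0\to v^\pm$. The capacities of the mode
in the surrounding polarizable medium are
\begin{equation}\label{eq:cap}
c_\pm=\inf\big\{\|\nabla w\|^2+\|Y^\pm w\|^2\ \big|\
w\text{ finitely supported},\ \ps{w,\rho}=1\big\}.
\end{equation}
They are functions of $\hat\omega$, and we define
\begin{equation}\label{eq:kappa}
\boxed{\kappa_\pm=\frac12\,\E\big[p(v)\,c_\pm\big].}
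\end{equation}

\begin{proposition}[Mean capacity]\label{prop:cap}
The limits $Y^\pm$ exist almost surely, and
$\nF/(2\sG(0))\le\kappa_\pm<\infty$.
\end{proposition}

\section{Screening of a local defect}\label{sec:defect}

Proposition~\ref{prop:rpa} would suggest that only the fraction $1-1/\epsilon$ of
a small charge is screened. This is never what happens in the nonlinear model.

\begin{theorem}[Total screening]\label{thm:total}
Let $\nu\in\ell^1(\Z^3)$. When $\eta\to0$, the following limits hold in
probability. For every $\varphi\in C_c^\infty(\R^3\setminus\{0\})$,
\[
\eta^2\sum_x\varphi(\eta x)V_\nu(x)\to0.
\]
For every $\zeta\in C_c^\infty(\R^3)$ equal to $1$ near the origin,
\[
\sum_x\zeta(\eta x)\rho_\nu(x)\to\sum_x\nu(x).
\]
\end{theorem}

The first limit says that $V_\nu$ has no Coulomb tail, and the second one that
the defect is neutralized.

\section{Macroscopic electrostatics}\label{sec:macro}

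We now fix $\nu\in C_c^\infty(\R^3)$ and $\gamma\ge0$, and consider
\[
\nu_\eta(x)=\eta^{\gamma+2}\nu(\eta x),\qquad
W_\eta(x)=\eta^{-\gamma}\,V_{\nu_\eta}(\lfloor x/\eta\rfloor).
\]
The total charge is of order $\eta^{\gamma-1}$. In vacuum, $W_\eta$ would
converge to $(-\Delta)^{-1}\nu$ for every $\gamma$.

\begin{theorem}[Macroscopic law]\label{thm:macro}
When $\eta\to0$, the potential $W_\eta$ converges in $L^6(\R^3)$, in probability,
to the following deterministic limit $W$.
\begin{enumerate}
\item If $\gamma>2$, $W$ is the solution in $\dot H^1(\R^3)$ of
$-\epsilon\Delta W=\nu$.
\item If $\gamma=2$, $W$ is the unique solution in $\dot H^1(\R^3)\cap L^3(\R^3)$
of
\[
\boxed{-\epsilon\Delta W+\kappa_+W_+^2-\kappa_-W_-^2=\nu,}
\]
and $|W(x)|\le C\ps x^{-2}$.
\item If $0\le\gamma<2$, then $W=0$.
\end{enumerate}
\end{theorem}

The scaling in which a gapped crystal is shown to be a dielectric in \cite{CL} is
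$\gamma=1$. It falls here in the perfectly screened regime. On the other hand,
for $\gamma=2$ the Thomas-Fermi law would give a potential of order $\eta^4$,
whereas the true one is of order $\eta^2$. If $\nu\ge0$ is not zero, the known
asymptotics for \eqref{eq:law} \cite{Ver} give
$W(x)\sim2\epsilon\kappa_+^{-1}|x|^{-2}$, whatever the size of the charge.

\begin{remark}
The quadratic term is a feature of the rHF model, in which an orbital interacts
with itself and may be partially filled. We make no claim about the many-body
problem, for which a Coulomb gap is expected \cite{ES}. Nor do we prove that the
potential of a fixed microscopic defect decays like $|x|^{-2}$, although
Theorem~\ref{thm:macro} suggests it.
\end{remark}

\section{Proofs}\label{sec:proofs}

From now on, $o(\cdot)$ and $O(\cdot)$ are understood in probability when the
quantity is random. ``With high probability'' (w.h.p.) means with probability
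tending to $1$ as $\eta\to0$. A quantity $X_\eta$ is \emph{negligible} if
$\PP(|X_\eta|>\eta^N)=O(\eta^N)$ for every $N$. We set
\[
\ell=\eta^{-1/200},\qquad u=\eta^\gamma,\qquad \se=u^2/\eta,
\]
so that $\se$ is the macroscopic unit of energy. Finally
$\zeta_r=\zeta(\cdot/r)$ where, unless stated otherwise, $0\le\zeta\le1$ is
smooth, equals $1$ on $\{|x|\le1/2\}$ and is supported in $\{|x|<1\}$.

\subsection{Preliminaries}
We use the following known facts. Under \eqref{eq:loc}, the spectrum in $I$ is
almost surely pure point and simple \cite{AW,Sim}. Its normalized eigenfunctions
$\psi_a$, of energies $E_a\in I$, will be called \emph{states}. They satisfy
\cite[Chapter~7]{AW}
\begin{equation}\label{eq:corr}
\E\sum_a|\psi_a(x)\psi_a(y)|\le Ce^{-c|x-y|}.
\end{equation}
Spectral averaging \cite{SW} and Minami's estimate \cite{Min,CGK} read
\begin{equation}\label{eq:WM}
\int_\R1_J(H_\Lambda)(x,x)\,d\omega_x=|J|,\qquad
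\PP\big(\tr1_J(H_\Lambda)\ge2\big)\le C|\Lambda|^2|J|^2,
\end{equation}
where $J$ is an interval and $\Lambda$ is finite in the second formula. In
particular, a fixed energy is almost surely not an eigenvalue. By Fatou's lemma
and H\"older's inequality, \eqref{eq:loc} extends to real $z\in I$ and, with the
exponent $\alpha/2$, to products of two resolvents. Lastly, for
$f\in C_c^\infty(I)$ the Helffer-Sj\"ostrand formula gives
\begin{equation}\label{eq:HS}
f(H_\Lambda)=\int m_f(z)(H_\Lambda-z)^{-1}\,d^2z,\qquad
|m_f(z)|\le C\|f\|_{C^4}|\operatorname{Im}z|^3,
\end{equation}
with $m_f$ supported in $I+i[-1,1]$.

The \emph{centre} $x_a$ of a state is the first point, in lexicographic order,
where $|\psi_a|$ is maximal. We write $s_a=\operatorname{sgn}E_a$.

\begin{lemma}[Localization]\label{lem:loc}
\begin{enumerate}
\item The sum of $\psi_a(y)^2$ over the pairs $(a,y)$ such that
$|y-x_a|\ge\ell$ and $\min(|y|,|x_a|)\le\eta^{-2}$ is negligible.
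\item Let $\ell\le r\le\eta^{-1}$ and $\varpi\ge\eta^2$. The probability that two
states with $|E_a|\le\varpi$ are centred in $B_r(x)\cup B_r(y)$ is at most
$Cr^6\varpi^2$, uniformly in $x,y$.
\item For $f\in C_c^\infty(\R)$ and $k\in\{1,2\}$, the difference
$f(H/\eta^k)(x,x)-f(H_{B_\ell(x)}/\eta^k)(x,x)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from \eqref{eq:corr}, since
$\psi_a(y)^2\le|\psi_a(x_a)\psi_a(y)|$. In (2), let
$\Lambda=B_{2r}(x)\cup B_{2r}(y)$. By (1) and translation invariance, the
restrictions of the two states to $\Lambda$ span a plane on which
$\|H_\Lambda f\|\le2\varpi\|f\|$, except with probability $O(\eta^N)$. Then
$H_\Lambda$ has two eigenvalues in $[-2\varpi,2\varpi]$, and \eqref{eq:WM}
applies. For (3), let $\Lambda=B_\ell(x)$. By the resolvent identity, the two
Green functions at $(x,x)$ differ by at most
$C|\operatorname{Im}z|^{-2}\sum_{y\in\partial\Lambda}|(H_\Lambda-z)^{-1}(x,y)|^\alpha$.
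We conclude by \eqref{eq:HS} and \eqref{eq:loc}.
\end{proof}

We shall compute averages over states with the formula
\begin{equation}\label{eq:palm}
\E\sum_a\psi_a(0)^2\,\Phi(\omega,E_a)
=\int_I\E\big[p(v_E)\,\Phi(\omega^E,E)\big]\,dE,\qquad
\omega^E=(v_E,\hat\omega),
\end{equation}
valid for $\Phi\ge0$. On the right side, the state of energy $E$ is
$g_E/\|g_E\|$. To see this, fix $\hat\omega$ such that $g_E\in\ell^2$ for almost
all $E\in I$, and let $\mu^{\omega_0}$ be the spectral measure of $\delta_0$. By
\eqref{eq:WM}, the $E$-marginal of $\mu^{\omega_0}(dE)\,d\omega_0$ is the
Lebesgue measure. If $g_E\in\ell^2$ and $v_E\ne\omega_0$, then
$\delta_0\in\operatorname{Ran}(H-E)$, and the set of such $E$ has zero
$\mu^{\omega_0}$-measure \cite{SW}. So the joint measure is carried by the graph
$\omega_0=v_E$, which is \eqref{eq:palm}.

Since $g_E-g=-E\,R(E)RH\delta_0$, we have in probability
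\begin{equation}\label{eq:gE}
\|g_E-g\|\to0\quad\text{and}\quad v_E-v=E\ps{g,g_E}=E\,(\|g\|^2+o(1))
\qquad\text{as }E\to0.
\end{equation}
The identity for $v_E-v$ comes from computing $\ps{Hg,g_E}$ at $\omega_0=v_E$.

\subsection{Proof of Proposition~\ref{prop:exist}}
The set $\cK$ is convex and compact for the weak operator topology, and
$\cE_\nu(0)<\infty$. Both terms of \eqref{eq:energy} are suprema of continuous
functions, hence lower semicontinuous. The first one is affine in $Q$ and the
second one is strictly convex in $\rho_Q$. \qed

\subsection{Proof of Proposition~\ref{prop:Y}}
Fix $\vartheta\in C_c^\infty(I\cap[-1,1])$ with $0\le\vartheta\le1$, equal to $1$
near $0$. The kernel of $\vartheta(H)P_t^\pm$ is controlled by \eqref{eq:corr}.
The operator $(1-\vartheta(H))P_t^\pm$ is a smooth function of $H$, uniformly in
$t$, so its kernel decays faster than any power by polynomial approximation. Thus
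\begin{equation}\label{eq:Pdecay}
\E\sup_{t\ge0}|P_t^\pm(x,y)|\le C_N\ps{x-y}^{-N}.
\end{equation}
For $t$ large we apply Lemma~\ref{lem:loc} with $\eta=1/t$ and $\varpi=\ell/t$.
The norm $\|P_t^\pm\delta_x\|\le1$ is negligible unless a state with
$0<\pm E_a\le\varpi$ is centred in $B_\ell(x)$. Hence
$\E\big[\|P_t^+\delta_x\|\,\|P_t^-\delta_y\|\big]\le C\ell^8t^{-2}=Ct^{-49/25}$.
Taking a geometric mean with \eqref{eq:Pdecay}, we get for every $q\ge1$
\begin{equation}\label{eq:K}
\E\,|P_t^+(x,x')P_t^-(y,y')|^q\le C_N\ps t^{-19/10}\ps{|x-x'|+|y-y'|}^{-N}.
\end{equation}
As $\frac27\cdot\frac{19}{10}>\frac12$, Minkowski's inequality in \eqref{eq:Y}
gives the bound. The sum over $z$ vanishes because $P_t^+P_t^-=0$. \qed

\subsection{Correctors and proof of Proposition~\ref{prop:rpa}}
By Proposition~\ref{prop:Y}, the stationary weights
\[
\mathfrak a(x)=\sum_{y,z}\ps{x-z}^8|Y(x,y;z)|,\qquad
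\mathfrak b(z)=1+\sum_{x,y}\mathfrak a(x)\ps{x-z}^8|Y(x,y;z)|
\]
belong to $L^{7/2}(\PP)$ and $L^{7/4}(\PP)$ respectively. For $r\ge1$ we have
\[
|\zeta_r(z)-\zeta_r(x)|\le Cr^{-1}\ps{x-z}^8\ps{x/r}^{-2}\ps{z/r}^{-5},
\]
since the left side vanishes unless $x$ or $z$ is in $B_r$. The Cauchy-Schwarz
inequality then yields, for any polynomially bounded $w$, the commutator estimate
\begin{equation}\label{eq:comm}
\sum_x\ps{x/r}^4\,\big|\sD(\zeta_rw)(x)-\zeta_r(x)\sD w(x)\big|^2
\le\frac C{r^2}\sum_z\ps{z/r}^{-10}\,\mathfrak b(z)\,w(z)^2.
\end{equation}

Let $\HH$ be the Hilbert space of stationary pairs, with squared norm
$\E|S(0)|^2$. Let $\HH_0$ be the closure of the $\sD\phi$ with $\phi$ bounded and
stationary, and let $Z_i$ be the projection of $\sD x_i$ on $\HH_0^\perp$. By
\eqref{eq:eps} and cubic symmetry, $\ps{Z_i,Z_j}_\HH=\epsilon\delta_{ij}$. We call
$S=(F,\Psi)\in\HH$ a \emph{regular flux} if $\sD^*S=0$ and if $\Psi$ is bounded and
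of finite range, with deterministic bounds.

For a bounded $\Psi$ we can write $Y^*\Psi=\nabla^*j_\Psi$. Indeed, choose in a
translation covariant way a shortest path from $x$ to $z$, with unit flow
$\pi_{xz}$, and let
\[
j_\Psi=\sum_{x,y,z}\Psi(x,y)Y(x,y;z)\,\pi_{xz}.
\]
This field has finite second moments by Proposition~\ref{prop:Y}. A regular flux
thus gives a stationary, square integrable and divergence free field
$J=F+j_\Psi$, and $\ps{S,\sD x_j}_\HH=\E J_j(0)$.

\begin{lemma}[Density of regular fluxes]\label{lem:dense}
Every element of $\HH_0^\perp$ is a limit of regular fluxes.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of random functions with $\phi(0)=0$ whose gradient is
stationary, square integrable and of mean zero. We recall two classical facts,
see for instance \cite{JKO}. A stationary field which is orthogonal to all
divergence free fields is the gradient of some $\phi\in\mathcal P$. Moreover, by
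the ergodic theorem and Rellich's theorem, such a $\phi$ is almost surely
sublinear:
\begin{equation}\label{eq:sublin}
r^{-1}\Big(r^{-3}\sum_{B_r}|\phi|^q\Big)^{1/q}\to0\qquad\text{for }q<6.
\end{equation}

Let $(F',\Psi')\in\HH$ be orthogonal to all regular fluxes. It suffices to show
that it lies in $\HH_0$. Testing with $\Psi=0$ gives $F'=\nabla\phi$ with
$\phi\in\mathcal P$. Testing with $(-j_\Psi,\Psi)$ then gives $\Psi'=Y\phi$. So
$(F',\Psi')=\sD\phi$.

Let now $S\in\HH_0^\perp$. By stationarity, $\sD^*S=0$ almost surely, hence
$\ps{S,\sD(\zeta_r\phi)}=0$. By \eqref{eq:comm},
\[
\Big|\frac1{r^3}\sum_x\zeta_r(x)\,S(x)\cdot\sD\phi(x)\Big|^2
\le C\Big(\frac1{r^3}\sum_x\frac{|S(x)|^2}{\ps{x/r}^4}\Big)
\Big(\frac1{r^5}\sum_z\frac{\mathfrak b(z)\phi(z)^2}{\ps{z/r}^{10}}\Big).
\]
The first factor is almost surely bounded. The second one tends to zero: on each
dyadic ball, use H\"older's inequality with $\mathfrak b\in L^{7/4}$ and
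\eqref{eq:sublin} with $q=14/3$. By the ergodic theorem,
$\ps{S,\sD\phi}_\HH=0$, so that $\sD\phi\in\HH_0$.
\end{proof}

\begin{lemma}[Bulk trial functions]\label{lem:bulk}
Let $W\in C_c^\infty(\R^3)$ and $\theta>0$. There exist a function $U_{\rm b}$
and a pair $S_{\rm b}=(F_{\rm b},\Psi_{\rm b})$, both vanishing when
$\eta x\notin\supp W$, with the following properties. Uniformly,
$U_{\rm b}=uW(\eta\,\cdot)+O(u\eta)$ and $\Psi_{\rm b}=O(u\eta)$, and the range of
$\Psi_{\rm b}$ is bounded. W.h.p.,
\begin{gather*}
\max\big(\|\sD U_{\rm b}\|^2,\|S_{\rm b}\|^2\big)
\le\se\Big(\epsilon\int|\nabla W|^2+\theta\Big),\\
\|\sD^*S_{\rm b}+u\eta^2\epsilon\,(\Delta W)(\eta\,\cdot)\|_\cC^2\le\theta\se.
\end{gather*}
The sum of $|\sD U_{\rm b}(x)|^2+|S_{\rm b}(x)|^2$ over any random set of
$o(\eta^{-3})$ sites is $o(\se)$.
\end{lemma}

\begin{proof}
Choose bounded stationary $\phi_i$ and regular fluxes $S_i$ such that
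$\sD(x_i+\phi_i)$ and $S_i$ are close to $Z_i$ in $\HH$. The mean of the $j$-th
component $J_{ij}$ of the field $J_i$ associated with $S_i$ is then close to
$\epsilon\delta_{ij}$. Summing over repeated indices, let
\[
U_{\rm b}(x)=uW(\eta x)+u\eta\,\partial_iW(\eta x)\phi_i(x),\qquad
S_{\rm b}(x)=u\eta\,\partial_iW(\eta x)S_i(x).
\]
By Taylor's formula and Proposition~\ref{prop:Y},
\[
\sD U_{\rm b}=u\eta\,\partial_iW(\eta\,\cdot)\,\sD(x_i+\phi_i),\qquad
F_{\rm b}+j_{\Psi_{\rm b}}=u\eta\,\partial_iW(\eta\,\cdot)\,J_i,
\]
up to errors whose squared $\ell^2$ norms have expectation
$O(u^2\eta)=o(\se)$. The first bound now follows from the ergodic theorem, and
the last assertion from the uniform integrability of a stationary $L^1$ field.

As $\nabla^*J_i=0$, applying $\nabla^*$ to the second expression gives
$-u\eta^2\partial_i\partial_jW(\eta x)J_{ij}(x-e_j)$, up to an error
$o(\sqrt\se)$ in $\cC$. After rescaling, $J_{ij}$ converges weakly in
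$L^2_{\rm loc}$ to its mean. The embedding of $L^2$ of a ball into
$\dot H^{-1}(\R^3)$ is compact, and the second bound follows.
\end{proof}

We can now prove Proposition~\ref{prop:rpa}, for which $u=1$. Let $W_*$ be the
claimed limit and let $W\in C_c^\infty$ be $\delta$-close to it in $\dot H^1$. By
Lemma~\ref{lem:bulk} with $\theta=\delta^2$, w.h.p.
$\nu_\eta=\sD^*S_{\rm b}+\nabla^*F'$ with $\|F'\|\le C\delta\sqrt\se$. The
functional $\mathcal I(V)=\frac12\|\sD V\|^2-\ps{\nu_\eta,V}$ is therefore bounded
below by $-\frac12(\|S_{\rm b}\|+\|F'\|)^2$. This lower bound is at least
$-\se(\frac\epsilon2\int|\nabla W_*|^2+C\delta)$, while $\mathcal I(U_{\rm b})$ is at
most $-\se(\frac\epsilon2\int|\nabla W_*|^2-C\delta)$. Hence
\[
\tfrac12\|\sD(U_{\rm b}-V_\eta)\|^2=\mathcal I(U_{\rm b})-\mathcal I(V_\eta)\le C\delta\se.
\]
We conclude with the Sobolev inequality
\begin{equation}\label{eq:sob}
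\|f(\lfloor\cdot/\eta\rfloor)\|_{L^6(\R^3)}\le C\eta^{1/2}\|\nabla f\|,
\end{equation}
since $\delta$ is arbitrary. \qed

\subsection{Proof of Proposition~\ref{prop:cap}}
A state close to the Fermi level is a rare event, which we produce by tuning
$\omega_0$. We thus need bounds which are uniform in $\omega_0$. The main point is
that only one side of the Fermi level can be resonant. Let $\sigma=\omega_0-v$ and
\[
\mu_x=\|R\delta_x\|+|g(x)|\,\|Rg\|.
\]
This function of $\hat\omega$ has a moment of order $\alpha/4$, uniformly in $x$.

\begin{lemma}[One-sided bounds]\label{lem:one}
For almost every $\hat\omega$ and every $\sigma\ne0$, zero is not an eigenvalue
of $H$. If $\widetilde P$ denotes $P^-$ for $\sigma>0$ and $P^+$ for $\sigma<0$,
then
\begin{gather*}
\|1(|H|\le\varpi)\delta_x\|\le\varpi\|R\delta_x\|+|g(x)|,\\
\|e^{-t|H|}\widetilde P\delta_x\|\le\mu_x/t,\qquad
\|\widetilde Pg\|\le|\sigma|\,\|Rg\|.
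\end{gather*}
\end{lemma}

\begin{proof}
From the definitions, $Hg=\sigma\delta_0$ and
\begin{equation}\label{eq:id}
f=HRf+\ps{g,f}\delta_0\qquad\text{for }f\text{ in the domain of }R.
\end{equation}
Taking $f=\delta_x$ gives the first bound. It also shows that $\ker H\subset\R g$.
Taking $f=g$ and applying $H$, we find $(\sigma-\|g\|^2H)\delta_0=H^2Rg$. On the
range of $\widetilde P$ we have $|\sigma-\|g\|^2H|\ge|H|$. Hence
$\widetilde P\delta_0=Hh$ for some $h=\widetilde Ph$ with $\|h\|\le\|Rg\|$. By
\eqref{eq:id}, $\widetilde P\delta_x=H(\widetilde PR\delta_x+g(x)h)$, which gives
the second bound. Finally $H\widetilde Pg=\sigma Hh$, so that
$\widetilde Pg=\sigma h$.
\end{proof}

When $\sigma\to0^\pm$, the operators $P_t^+$ and $P_t^-$ converge strongly. On
$g^\perp$ this is the continuity of the functional calculus, as the kernel of $H$
at $\sigma=0$ is $\R g$. On $g$ it follows from the last bound of
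Lemma~\ref{lem:one}. In addition,
\begin{equation}\label{eq:dom}
\|P_t^+\delta_x\|\,\|P_t^-\delta_y\|\le\min\big(1,(\mu_x+\mu_y)/t\big).
\end{equation}
By dominated convergence in \eqref{eq:Y}, the limits $Y^\pm$ exist, and
\begin{equation}\label{eq:Ylim}
Y\delta_z\to Y^\pm\delta_z\ \text{ in }\ell^2,\qquad
Y(x,y;\cdot)\to Y^\pm(x,y;\cdot)\ \text{ in }\ell^1.
\end{equation}

Fix a compact interval $\Sigma$ containing $\supp p$ in its interior. Below, a
prime refers to a second value of $\omega_0$, and $\sup_\Sigma$ is the supremum
over both values in $\Sigma\setminus\{v\}$.

\begin{lemma}[Locality]\label{lem:Xi}
Let $\Xi(x,y;z)=\sup_\Sigma|Y(x,y;z)-Y'(x,y;z)|$. For every $N$,
\[
\E\,\Xi(x,y;z)^{\alpha/4}\le C_N\ps{|x|+|y|+|z|}^{-N}.
\]
\end{lemma}

\begin{proof}
We first show that
$\Theta(x)=\sup_\Sigma\sup_{t,\pm}\|(P_t^\pm-P_t^{\pm\prime})\delta_x\|\le2$
satisfies $\E\,\Theta(x)\le C_N\ps x^{-N}$. Let $\varpi=|x|^{-M}$ with $M$ large.
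We split the function $e^{-t|E|}1(\pm E>0)$ with the partition
\[
1=\vartheta(E/\varpi)+\big[\vartheta(E)-\vartheta(E/\varpi)\big]+\big[1-\vartheta(E)\big].
\]
By Lemma~\ref{lem:one}, the first piece contributes at most
$2\min(1,\varpi\|R\delta_x\|+|g(x)|)$, whose expectation is
$O(\varpi^\alpha+e^{-c|x|})$. The third piece contributes $O(|x|^{-N})$, because
polynomials in $H$ and $H'$ of degree less than $|x|$ agree on $\delta_x$. The
second piece has a $C^4$ norm $O(\varpi^{-4})$, uniformly in $t$. Krein's formula
\[
(H-z)^{-1}(x,y)=R(z)(x,y)+(H-z)^{-1}(0,0)\,g_z(x)g_z(y)
\]
and $\|g_z\|\le C/|\operatorname{Im}z|$ give
\[
\|((H-z)^{-1}-(H'-z)^{-1})\delta_x\|\le C|\operatorname{Im}z|^{-3}|g_z(x)|^\alpha.
\]
By \eqref{eq:HS} and \eqref{eq:loc}, the second piece contributes
$O(\varpi^{-4}e^{-c|x|})$ in expectation. This proves the bound on $\Theta$.

Changing $\omega_0$ changes $P_t^\pm(x,z)$ by at most $\min(\Theta(x),\Theta(z))$,
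and $\max(|x|,|z|)\ge|x-z|/2$. Therefore \eqref{eq:Pdecay} remains true with a
supremum over $\omega_0\in\Sigma\setminus\{v\}$ inside the expectation. Let
$\Theta_1$ be the supremum over $t$ and $\Sigma$ of the change in
$P_t^+(x,z)P_t^-(z,y)$. It is at most $2\Theta(z)$, and it decays in $|x-z|$ and
$|y-z|$ by the previous remark. Thus
$\E\,\Theta_1\le C_N\ps{|x|+|y|+|z|}^{-N}$. By \eqref{eq:dom},
\[
\Xi(x,y;z)\le C\int_0^\infty\min(\Theta_1,\mu_z/t)\frac{dt}{\sqrt t}
\le C\sqrt{\Theta_1\mu_z},
\]
and the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\begin{lemma}[Dual formula for the capacity]\label{lem:dual}
Almost surely on $\{p(v)>0\}$,
\[
1/c_\pm=\inf\big\{\|\rho-(Y^\pm)^*\Psi\|_\cC^2+\|\Psi\|^2\ \big|\
\Psi\text{ finitely supported}\big\}.
\]
\end{lemma}

\begin{proof}
The infimum is the squared distance in $\cC\oplus\ell^2$ from $(\rho,0)$ to the
space of the $((Y^\pm)^*\Psi,-\Psi)$. The orthogonal complement of this space
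consists of the $(-\Delta w,Y^\pm w)$ with $w\in\dot H^1$ and $Y^\pm w\in\ell^2$.
So the infimum equals the supremum of
$\ps{w,\rho}^2/(\|\nabla w\|^2+\|Y^\pm w\|^2)$ over such $w$. It remains to show
that $\zeta_rw\to w$ for the norm in the denominator.

Let $Y$ be computed with a typical value of $\omega_0$. By Lemma~\ref{lem:Xi},
$Y^\pm-Y$ has a summable kernel. So $\sD w\in\ell^2$, and it suffices to prove
that $\sD(\zeta_rw)\to\sD w$. By H\"older's inequality and the ergodic theorem for
$\mathfrak b^{3/2}$, the right side of \eqref{eq:comm} is at most
$C(\omega)\|w\|_{\ell^6}^2$, uniformly in $r$. It tends to zero when $w$ is
finitely supported, hence for all $w\in\ell^6$.
\end{proof}

To each state $a$ we attach two approximate capacities, which depend on $\eta$:
\begin{align*}
c_a&=\min\big\{\|\sD w\|^2\ \big|\ \supp w\subset B_{2\ell}(x_a),\ |w|\le\ell,\
\ps{w,\psi_a^2}=1\big\},\\
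1/\tilde c_a&=\min\big\{\|\psi_a^2-Y^*\Psi\|_\cC^2+\|\Psi\|^2\ \big|\
\supp\Psi\subset B_{2\ell}(x_a)^2\big\}.
\end{align*}
We call $w_a$ and $\Psi_a$ the minimizers, and set $c_a=\infty$ if no $w$ is
admissible. Taking $\Psi=0$, and writing
$1=\ps{w_a,\psi_a^2-Y^*\Psi_a}+\ps{Yw_a,\Psi_a}$, we see that
\begin{equation}\label{eq:weak}
1/\sG(0)\le\tilde c_a\le c_a.
\end{equation}
In the next lemma we discard the event $v_E=v$. It carries no weight in
\eqref{eq:palm}, since $0$ is almost surely not an eigenvalue.

\begin{lemma}[States near the Fermi level]\label{lem:near}
Consider the configuration $\omega^E$ and its state $a$ of energy $E\in I$.
\begin{enumerate}
\item If $\eta\to0$ and $E\to0^\pm$, then $c_a$ and $\tilde c_a$ converge to
$c_\pm$ in probability on $\{p(v)>0\}$.
\item For $1\le T\le\eta^{-7}$ and $\eta$ small,
$\PP(c_a>T,\ v_E\in\Sigma)\le CT^{-4/3}$, uniformly in $E$.
\end{enumerate}
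\end{lemma}

\begin{proof}
(1) Along a subsequence, \eqref{eq:gE} holds almost surely. Then
$\sigma=v_E-v\to0^\pm$ and $\psi_a^2\to\rho$ in $\ell^1$. The centre $x_a$ stays
bounded, since $|g_E(x_a)|\ge g_E(0)=1$. Any finitely supported $w$ with
$\ps{w,\rho}=1$ is eventually admissible, after normalization. So
\eqref{eq:Ylim} gives $\limsup c_a\le c_\pm$. In the same way,
Lemma~\ref{lem:dual} gives $\limsup1/\tilde c_a\le1/c_\pm$. We conclude by
\eqref{eq:weak}.

(2) Let $r=T^{1/2000}\le\ell$. By \eqref{eq:loc}, we have
$\sum_{|x|>r/2}g_E(x)^2<1/2$ except with probability $Ce^{-cr}$. In that case
$|x_a|\le r/2$ and $\ps{\zeta_r,\psi_a^2}\ge1/2$, so that a multiple of $\zeta_r$
is admissible. Let $\sD'$ be computed with an independent value of $\omega_0$, of
law $p$. Since $Y\zeta_r=Y(\zeta_r-1)$, and likewise for $Y'$,
\[
\sqrt{c_a}\le2\|\sD'\zeta_r\|+2\sum_{|z|>r/2}\ \sum_{x,y}\Xi(x,y;z).
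\]
By \eqref{eq:comm} with $w=1$, the norm of $\|\sD'\zeta_r\|^2$ in $L^{3/2}(\PP)$ is
at most $Cr$. By Lemma~\ref{lem:Xi}, the sum exceeds $1$ with probability at most
$C_Nr^{-N}$. The probability in (2) is thus at most
$C(r/T)^{3/2}+C_Nr^{-N}\le CT^{-4/3}$.
\end{proof}

Lemma~\ref{lem:near} implies $\PP(c_\pm>T,\ p(v)>0)\le CT^{-4/3}$, whence
$\kappa_\pm<\infty$. The lower bound on $\kappa_\pm$ follows from \eqref{eq:weak}.
This ends the proof of Proposition~\ref{prop:cap}. \qed

\subsection{Averaging over the resonant states}
Fix $A>1$ and let $\varpi=\eta^{8/5}$. Let $\cR$ be the set of states with
$|E_a|\le\varpi$ and $|x_a|\le A/\eta$. By Lemma~\ref{lem:loc}(2), except with
probability $O(\eta^{-3}\ell^{24}\varpi^2)=o(1)$,
\begin{equation}\label{eq:sep}
\text{the centres in $B_{2A/\eta}$ of the states with $|E_a|\le\varpi$ are
$10\ell^4$ apart.}
\end{equation}
By Proposition~\ref{prop:Y},
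\begin{equation}\label{eq:Yloc}
\sum|Y(x,y;z)|\ \text{ over }|x-z|\ge\ell,\ \min(|x|,|z|)\le\eta^{-2},\
\text{ is negligible.}
\end{equation}
Moreover, w.h.p. $c_a\le\eta^{-7}$ for all $a\in\cR$. To see this, take for $w$ a
multiple of the indicator function of $B_\ell(x_a)$, and note that
$\sum_{|z|\le2A/\eta}\|\sD\delta_z\|=O(\eta^{-3})$.

\begin{lemma}[Law of large numbers]\label{lem:lln}
Let $K>0$ and let $(m_a,m_\pm)$ be one of $(1,1)$, $(c_a,c_\pm)$ or
$(\min(\tilde c_a,K),\min(c_\pm,K))$. For every $\Phi\in C_c(\R^3\times[0,\infty))$,
in probability,
\[
\eta\sum_{\pm E_a>0}m_a\,\Phi\big(\eta x_a,|E_a|/\eta^2\big)\to
\E[p(v)m_\pm]\iint\Phi(x,\xi)\,dx\,d\xi.
\]
If $\gamma\ge2$, the sum of $c_a$ over the states of $\cR$ with $|E_a|\le Cu$ is
$O(u\eta^{-3})$.
\end{lemma}

\begin{proof}
We may truncate $m_a$ at $\eta^{-7}$. By \eqref{eq:palm} and
Lemma~\ref{lem:near}(2), for any interval $J\subset I$,
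\[
\E\sum_{E_a\in J}\psi_a(x)^2m_a\le C|J|.
\]
We insert $1=\sum_x\psi_a(x)^2$ and use Lemma~\ref{lem:loc}(1). This proves the
last assertion. It also shows that the sum in the first one is, up to $o(1)$,
\[
\eta\sum_x\sum_{\pm E_a>0}\psi_a(x)^2\,m_a\,\Phi(\eta x,|E_a|/\eta^2).
\]
Let $m$ be a bounded function of finitely many $\omega_y$ with $y\ne0$, and let
$m_x$ be its translate to $x$. We replace $m_a$ by $m_x$. By \eqref{eq:palm}, the
error in $L^1(\PP)$ is at most $C\int\E[p(v_E)|m_a-m|]\,d\xi$, where
$E=\pm\eta^2\xi$ and $\xi$ runs over a bounded interval. Lemma~\ref{lem:near} gives
both convergence and uniform integrability, so this error tends to
$C\,\E[p(v)|m_\pm-m|]$. It can be made arbitrarily small by the choice of $m$. By
\eqref{eq:WM}, we may then also approximate $\Phi$ by sums of products
$\varphi(x)f(\pm\xi)$ of smooth functions, with $f$ supported in $\pm(0,\infty)$.

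We are left with $\eta\sum_x\varphi(\eta x)\,\sn_x\,m_x$, where
$\sn_x=f(H/\eta^2)(x,x)$. Its expectation converges to the right limit by
\eqref{eq:palm} and \eqref{eq:gE}. By Lemma~\ref{lem:loc}(3), terms at distance more
than $2\ell$ have covariance $O(\eta^N)$. As $\E\,\sn_x^2=O(\eta^2)$, the variance is
$O(\eta\ell^3)$.
\end{proof}

\begin{lemma}[Coulomb energy of the resonant charges]\label{lem:coul}
Let $(b_a)_{a\in\cR}$ be uniformly bounded random weights, vanishing unless
$|E_a|\le M\eta^2$. Assume that $\eta\sum_ab_a\delta_{\eta x_a}$ converges weakly,
in probability, to a function $f\in C_c(\R^3)$. Let $\varrho_a$ be either
$\psi_a^2$ or $\psi_a^2-Y^*\Psi_a$. Then there are vector fields $F_a$ supported in
$B_{\ell^4}(x_a)$, with $\|F_a\|\le\|\varrho_a\|_\cC$ up to a negligible error, such
that
\[
\eta\,\Big\|\sum_ab_a(\varrho_a-\nabla^*F_a)-\eta^2f(\eta\,\cdot)\Big\|_\cC^2\to0.
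\]
\end{lemma}

\begin{proof}
We have $\sum_x\varrho_a(x)=1$, and $\|\varrho_a\|_\cC$ and $\|\Psi_a\|$ are bounded
by \eqref{eq:weak}. By Lemma~\ref{lem:loc}(1) and \eqref{eq:Yloc}, we may cut
$\varrho_a$ off outside $B_{3\ell}(x_a)$ with a negligible error in $\ell^1$. Then
$\|\varrho_a\|_{\ell^1}\le C\ell^{3/2}$. Since
$|\nabla^k\sG(x)|\le C\ps x^{-1-k}$, the field $\nabla\sG\star\varrho_a$ is
$O(\ell^{-8})$ at distance of order $\ell^4$ from $x_a$. Let
\[
F_a=\zeta_{\ell^4}(\cdot-x_a)\,\nabla\sG\star\varrho_a,\qquad
\bar\varrho_a=\varrho_a-\nabla^*F_a.
\]
The charge $\bar\varrho_a$ is supported in $B_{2\ell^4}(x_a)$ and is
$O(\ell^{-12})$. Its sum is $1$, up to a negligible error.

We expand the square. There are $O(\eta^{-1})$ nonzero weights, so the diagonal
terms contribute $O(\ell^{-4})$. Fix $\theta>0$. By \eqref{eq:sep}, the pairs
$a\ne a'$ with $|x_a-x_{a'}|\le\theta/\eta$ contribute at most
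\[
C\eta\sum_{\substack{x,y\in B_{2A/\eta}\\3\ell\le|x-y|\le2\theta/\eta}}
\frac{\sn_x\,\sn_y}{|x-y|},\qquad \sn_x=h(H/\eta^2)(x,x),
\]
where $h\in C_c^\infty(\R)$ satisfies $h\ge1_{[-M,M]}$. By
Lemma~\ref{lem:loc}(3) and \eqref{eq:WM}, $\E\,\sn_x\sn_y\le C\eta^4$ in this sum,
so its expectation is at most $C\theta^2$. For the other pairs we use
$\sG(x)\sim(4\pi|x|)^{-1}$ and the weak convergence. Letting $\theta\to0$, we find
that $\eta\|\sum_ab_a\bar\varrho_a\|_\cC^2\to\|f\|_{\dot H^{-1}}^2$. The cross term
converges to $-2\|f\|_{\dot H^{-1}}^2$, because the rescaled potential of
$f(\eta\,\cdot)$ converges uniformly to a continuous function. The last term
converges to $\|f\|_{\dot H^{-1}}^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:total}}
Write $V=V_\nu$ and let $Q_\nu$ be a minimizer. From
$\cE_\nu(Q_\nu)\le\cE_\nu(0)$ we get $\|\nabla V\|\le\|\nu\|_\cC$ and
$\|\rho_\nu\|_\cC\le2\|\nu\|_\cC$. Differentiating $\cE_\nu((1-t)Q_\nu+tQ)$ at $t=0$
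gives, for any finite rank $Q\in\cK$,
\begin{equation}\label{eq:EL}
\ps{V,\rho_Q}\le\cT(Q)-\cT(Q_\nu)+\ps{V,\rho_\nu}\le\cT(Q)+2\|\nu\|_\cC^2.
\end{equation}
By linearity we may assume that $0\le\varphi\le1$. Let $0<\theta<1$ and let
$f\in C_c^\infty(0,\theta)$ be nonzero, with $0\le f\le1$. We take
\[
Q=\sum_af(E_a/\eta)\,\varphi(\eta x_a)\proj{\psi_a},\qquad \sn_x=f(H/\eta)(x,x).
\]
By \eqref{eq:palm}, $\E\,\sn_x=\eta m_\eta$ with $m_\eta\to\nF\int f>0$. We have
$\cT(Q)\le\theta\eta\tr Q$, and by stationarity
$\E\tr Q=\eta m_\eta\sum_x\varphi(\eta x)$. Write
\[
\rho_Q=\eta m_\eta\,\varphi(\eta\,\cdot)+\xi+\xi',\qquad
\xi(x)=\varphi(\eta x)(\sn_x-\E\,\sn_x).
\]
By Lemma~\ref{lem:loc}(1), $|\xi'|\le C\eta\ell\,\sn\,1_{B_{C/\eta}}$ up to a
negligible error in $\ell^1$. As $0\le\sn_x\le1$, this gives
$\|\xi'\|_\cC\le C\|\xi'\|_{\ell^{6/5}}=O(\eta^{-2/3}\ell)$. By
Lemma~\ref{lem:loc}(3),
\[
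\E\|\xi\|_\cC^2\le C\eta^{-3}\,\E\Big[\sn_0\sum_{|y|\le2\ell}\sn_y\Big]+O(1).
\]
The inner sum is at most $2$, unless two states with $|E_a|\le\eta$ are centred in
$B_{3\ell}$ or the negligible quantity of Lemma~\ref{lem:loc}(1) exceeds $1$. By
Lemma~\ref{lem:loc}(2), the expectation is $O(\eta+\ell^9\eta^2)=O(\eta)$. Hence
$\eta\xi$ is bounded in probability in $\cC$. It vanishes on any fixed finite set
for small $\eta$. Approximating $V$ in $\dot H^1$ by $\zeta_rV$, we deduce that
$\eta\ps{V,\xi}\to0$.

Multiplying \eqref{eq:EL} by $\eta/m_\eta$, we obtain
\[
\eta^2\sum_x\varphi(\eta x)V(x)\le\theta X_\eta+o(1),\qquad
X_\eta=\eta^2\tr Q/m_\eta,\qquad \E X_\eta\to\int\varphi.
\]
As $\theta$ is arbitrary, the positive part of the left side tends to zero. For
the negative part, take $f$ supported in $(-\theta,0)$ and use $-Q$. This proves
the first limit. Finally, with $\zeta$ as in the statement,
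\[
\sum_x\zeta(\eta x)(\nu-\rho_\nu)(x)
=-\eta^2\sum_x(\Delta\zeta)(\eta x)V(x)+O(\eta^{3/2}\|V\|_{\ell^6}),
\]
and the first limit applies to $\varphi=\Delta\zeta$. \qed

\subsection{Proof of Theorem~\ref{thm:macro}}
We first assume that $\gamma\ge2$. We shall construct a trial potential and a trial
state whose energies nearly agree. All the estimates hold w.h.p., and we work on
the event \eqref{eq:sep}.

\subsubsection*{Step 1. The limit problem}
Let $\cN(W)=\kappa_+W_+^2-\kappa_-W_-^2$ if $\gamma=2$, and $\cN=0$ if $\gamma>2$.
The claimed limit $W_*$ is the unique minimizer of the strictly convex functional
\[
\cJ(W)=\int\frac\epsilon2|\nabla W|^2+\frac13W\cN(W)-\nu W.
\]
Multiplying its equation by $W_*$ gives $-\cJ(W_*)=\cJ^*(W_*)$, where
\[
\cJ^*(W)=\int\frac\epsilon2|\nabla W|^2+\frac23W\cN(W).
\]
If $\gamma=2$, then $\pm C\ps x^{-2}$, with $\ps x$ replaced by $(1+|x|^2)^{1/2}$,
are a supersolution and a subsolution for large $C$. By the comparison principle
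$|W_*|\le C\ps x^{-2}$, and in particular $W_*\in L^{12/5}$. Recall that
$L^{6/5}\subset\dot H^{-1}$. In both cases, given $0<\delta<1$, we can therefore
choose $W\in C_c^\infty$ such that
\[
\|W-W_*\|_{\dot H^1}+|\cJ(W)-\cJ(W_*)|+|\cJ^*(W)-\cJ^*(W_*)|
+\|\nu+\epsilon\Delta W-\cN(W)\|_{\dot H^{-1}}\le\delta.
\]
We fix $A$ with $\supp W\subset\{|x|<A-1\}$. Let $\cN_K$ be defined as $\cN$, with
$c_\pm$ replaced by $\min(c_\pm,K)$ in \eqref{eq:kappa}. We fix $K$ such that
$\|\cN(W)-\cN_K(W)\|_{\dot H^{-1}}\le\delta$. Lastly we take $\theta>0$ small,
depending on $\delta$ and $W$, and we let $U_{\rm b}$ and $S_{\rm b}$ be given by
Lemma~\ref{lem:bulk}. The constants in front of $\delta$ below do not depend on
these choices.

\subsubsection*{Step 2. The trial potential}
We correct $U_{\rm b}$ so that no level crosses the Fermi energy:
\[
U=U_{\rm b}-\sum_{a\in\cR}s_ad_aw_a,\qquad
d_a=\big(s_auW(\eta x_a)+2\theta u-|E_a|\big)_+.
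\]
The $w_a$ have disjoint supports, so $\|U\|_\infty\le Cu\ell$. By
Lemma~\ref{lem:loc}(1), the numbers $U_{aa}=\ps{U,\psi_a^2}$ satisfy
\begin{equation}\label{eq:constr}
s_aU_{aa}\le|E_a|-\theta u\qquad\text{for all }a\in\cR.
\end{equation}
Only $O(\eta^{-1})$ of the $d_a$ are nonzero. By \eqref{eq:Yloc}, $\sD w_a$ is
carried by $B_{3\ell}(x_a)$ up to a negligible error. Hence the $\sD w_a$ are
essentially orthogonal to each other and, by the last assertion of
Lemma~\ref{lem:bulk}, to $\sD U_{\rm b}$:
\[
\|\sD U\|^2=\|\sD U_{\rm b}\|^2+\sum_ad_a^2c_a+o(\se).
\]
By Lemma~\ref{lem:lln}, the sum is $O(u^3\eta^{-3})=o(\se)$ if $\gamma>2$. If
$\gamma=2$, it is at most
\[
\se\Big(\sum_\pm\frac{2\kappa_\pm}3\int_{|x|\le A+1}(\pm W+2\theta)_+^3+o(1)\Big).
\]
Moreover $\ps{\nu_\eta,U}=\se(\int\nu W+o(1))$, as the correction contributes only
$O(u^2\eta\ell^4)$. For $\theta$ small, we arrive at
\begin{equation}\label{eq:dualE}
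\ps{\nu_\eta,U}-\frac{\|\sD U\|^2}{2(1-3\theta)}\ge\se\big(-\cJ(W_*)-C\delta\big).
\end{equation}

\subsubsection*{Step 3. Lower bound on the energy}
We claim that, up to a negligible error, every $Q\in\cK$ satisfies
\begin{equation}\label{eq:Tlow}
\cT(Q)\ge\ps{U,\rho_Q}-\frac{\|YU\|^2}{2(1-3\theta)}.
\end{equation}
We may assume that $\cT(Q)<\infty$. Let $\Pi$ be the projector on the states of
$\cR$ and $\Pi_1=1(|H|>\varpi)$. By \eqref{eq:sep}, the states which span the range
of $1-\Pi-\Pi_1$ are centred at distance more than $\ell$ from $\supp U$, and those
of $\cR$ are far from each other. By Lemma~\ref{lem:loc}(1), the multiplication
operator $U$ differs by a negligible trace norm from
\[
\hat U=\sum_{a\in\cR}U_{aa}\proj{\psi_a}+\Pi U\Pi_1+\Pi_1U\Pi+\Pi_1U\Pi_1.
\]
Let $\beta=\|U\|_\infty^2/(\theta\varpi)$. We have $\beta=o(u)$ and
$\|U\|_\infty=o(\varpi)$. By the Cauchy-Schwarz inequality,
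\[
\hat U^{++}-\hat U^{--}\le\sum_{a\in\cR}(s_aU_{aa}+\beta)\proj{\psi_a}
+2\theta\varpi\,\Pi_1\le|H|-k(H).
\]
Here $k(E)=(1-2\theta)|E|$ for $|E|>\varpi$, $k(E_a)=|E_a|-s_aU_{aa}-\beta$ for
$a\in\cR$, and $k=0$ elsewhere. By \eqref{eq:constr},
$k(E_a)\ge\max(0,|E_a|-\theta\varpi)$. The operator $\hat U^{+-}$ is the spectral
restriction of $U^{+-}$ to the pairs of energies $(E,E')$ such that one is larger than
$\varpi$ in modulus, and the other is either also larger or belongs to a state of
$\cR$. For these pairs,
\[
k(E)+k(E')\ge(1-3\theta)(|E|+|E'|).
\]
As in \cite{CDL}, the constraint $Q\in\cK$ gives $Q^2\le Q^{++}-Q^{--}$. Therefore
\begin{align*}
\cT(Q)-\tr\hat UQ
&\ge\|k(H)^{\frac12}Q^{+-}\|^2+\|Q^{+-}k(H)^{\frac12}\|^2-2\ps{\hat U^{+-},Q^{+-}}\\
&\ge-\frac{\|\cL^{-\frac12}U^{+-}\|^2}{1-3\theta},
\end{align*}
which is \eqref{eq:Tlow}. We apply it to a minimizer. With $V=V_{\nu_\eta}$, we have
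$\ps{U,\rho_{\nu_\eta}}=\ps{U,\nu_\eta}-\ps{\nabla U,\nabla V}$. Using
\eqref{eq:dualE}, we obtain
\begin{equation}\label{eq:low}
\min\cE_{\nu_\eta}\ge\frac12\|\nabla(V-U)\|^2+\se\big(-\cJ(W_*)-C\delta\big).
\end{equation}

\subsubsection*{Step 4. The trial state}
If $\gamma>2$ we set $b_a=0$. If $\gamma=2$ we set, for $a\in\cR$,
\[
b_a=s_a\min(\tilde c_a,K)\,\big(s_aW(\eta x_a)-|E_a|/\eta^2\big)_+.
\]
By Lemma~\ref{lem:lln}, $\eta\sum_ab_a\delta_{\eta x_a}$ converges weakly to
$\cN_K(W)$, and
\begin{equation}\label{eq:third}
\max\Big(u\sum_a|b_aE_a|,\ \frac{u^2}2\sum_a\frac{b_a^2}{\tilde c_a}\Big)
\le\se\Big(\frac13\int W\cN(W)+o(1)\Big).
\end{equation}
Let $F_a$ be given by Lemma~\ref{lem:coul} for $\varrho_a=\psi_a^2-Y^*\Psi_a$, and let
\[
S=(F,\Psi)=S_{\rm b}-u\sum_ab_a(F_a,\Psi_a).
\]
The pairs $(F_a,\Psi_a)$ with $b_a\ne0$ have disjoint supports, which cover
$O(\eta^{-1}\ell^{12})$ sites. By Lemma~\ref{lem:bulk},
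\begin{equation}\label{eq:S}
\|S\|^2\le\|S_{\rm b}\|^2+u^2\sum_ab_a^2/\tilde c_a+o(\se).
\end{equation}

We now define $X=2^{-\frac12}\cL^{-\frac12}(P^+\Psi P^-)$ and
\[
Q=X+X^*+(1+\theta)(XX^*-X^*X)+u\sum_ab_a\proj{\psi_a}.
\]
By Schur's test,
\[
\|X\|^2\le\sum_{x,y}\Psi(x,y)^2\,\mathfrak c(x,y),\qquad
\mathfrak c(x,y)=\sum_{x',y'}\int_0^\infty|P_t^+(x,x')P_t^-(y,y')|\,dt,
\]
and $\mathfrak c(x,y)$ is bounded in $L^{3/2}(\PP)$ by \eqref{eq:K}. The part
$\Psi_{\rm b}$ contributes $O(\se)$. The remaining part of $\Psi$ is present only if
$\gamma=2$. It has $O(\eta^{-1}\ell^6)$ entries of size $O(u)$, located in a
deterministic set of $O(\eta^{-3}\ell^3)$ pairs. By H\"older's inequality it
contributes $O(u^2\eta^{-7/3}\ell^4)=O(\eta^{5/3}\ell^4)$, while
$\sqrt\se=\eta^{3/2}$. In all cases
\begin{equation}\label{eq:X}
\|X\|^2=o(\sqrt\se).
\end{equation}
In particular $Q^{++}$ and $Q^{--}$ have operator norms less than
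$\theta/(1+\theta)$. Then
\[
Q^{++}\ge X(1+Q^{--})^{-1}X^*,\qquad -Q^{--}\ge X^*(1-Q^{++})^{-1}X.
\]
These are the Schur complement conditions for $0\le P^-+Q\le1$, so $Q\in\cK$. Its
kinetic term is
\[
\cT(Q)=(1+\theta)\ps{X,\cL X}+u\sum_a|b_aE_a|
\le\frac{1+\theta}2\|\Psi\|^2+u\sum_a|b_aE_a|.
\]
The density of $X+X^*$ is $Y^*\Psi$. That of $XX^*-X^*X$ is $o(\sqrt\se)$ in
$\ell^1$ by \eqref{eq:X}, hence also in $\cC$. Thus, up to $o(\sqrt\se)$ in $\cC$,
\[
\nu_\eta-\rho_Q=\nabla^*F+\nu_\eta-\sD^*S_{\rm b}
-u\sum_ab_a(\varrho_a-\nabla^*F_a).
\]
By Lemmas~\ref{lem:bulk} and~\ref{lem:coul} and the choice of $W$ and $K$, this
gives $\|\nu_\eta-\rho_Q\|_\cC\le\|F\|+C\delta\sqrt\se$. Together with
\eqref{eq:third} and \eqref{eq:S}, we get
\begin{equation}\label{eq:up}
\cE_{\nu_\eta}(Q)\le\se\big(\cJ^*(W)+C\delta\big)\le\se\big(-\cJ(W_*)+C\delta\big).
\end{equation}

\subsubsection*{Step 5. Conclusion for $\gamma\ge2$}
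By \eqref{eq:low} and \eqref{eq:up}, $\|\nabla(V-U)\|^2\le C\delta\se$. By
\eqref{eq:sob}, $W_\eta$ is within $C\sqrt\delta$ of
$u^{-1}U(\lfloor\cdot/\eta\rfloor)$ in $L^6(\R^3)$. The latter function converges
to $W$ in $L^6$, because the correction $u^{-1}(U-U_{\rm b})$ is $O(\ell)$ on a
rescaled set of measure $O(\eta^2\ell^3)$. As $\delta$ is arbitrary,
$W_\eta\to W_*$.

\subsubsection*{Step 6. The case $0\le\gamma<2$}
Take $A$ with $\supp\nu\subset\{|x|<A\}$ and $M\ge\|\nu\|_\infty/\nF$. For
$a\in\cR$, let
\[
b_a=\frac{s_a\,(s_a\nu(\eta x_a))_+}{M\nF}\,1(|E_a|\le M\eta^2),\qquad
Q=u\sum_ab_a\proj{\psi_a}.
\]
Since $u|b_a|\le1$, we have $Q\in\cK$. Lemma~\ref{lem:lln} extends to the sharp
energy cutoff by monotone approximation. It shows that
$\eta\sum_ab_a\delta_{\eta x_a}$ converges weakly to $\nu$, that
$\eta\sum_ab_a^2\le C/M$ w.h.p., and that $\cT(Q)=O(Mu\eta)=o(\se)$. By
Lemma~\ref{lem:coul} with $\varrho_a=\psi_a^2$,
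\[
\|\nu_\eta-\rho_Q\|_\cC\le u\Big(\sG(0)\sum_ab_a^2\Big)^{1/2}+o(\sqrt\se).
\]
Hence, w.h.p., $\|\nabla V_{\nu_\eta}\|^2\le2\cE_{\nu_\eta}(Q)\le C\se/M$. As $M$
is arbitrarily large, \eqref{eq:sob} gives $W_\eta\to0$. \qed

\end{document}
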